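# Near-Exact Flow Sparsification Requires Exponential Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** A flow sparsifier of quality $1+\epsilon$ replaces a network with $k$ terminals by one that routes the same multicommodity demands, up to a factor $1+\epsilon$. Krauthgamer and Mosenzon [SODA 2023] proved that for $\epsilon=0$ its size cannot be bounded in terms of $k$, and asked for bounds on the worst-case size $f(k,\epsilon)$ when $\epsilon>0$. For fixed $k$, their lower bounds are at most polynomial in $1/\epsilon$.

We prove that
$$f(k,\epsilon)=2^{(1/\epsilon)^{\Theta(k^2)}}$$
whenever $k$ exceeds an absolute constant and $\epsilon$ is below a fixed inverse polynomial in $k$. In particular, a constant number of terminals forces size exponential in $1/\epsilon$. The lower bound holds for arbitrary sparsifiers. Its proof extracts from the sparsifier a randomized simulation of a permutation branching program. For six terminals we prove the weaker bound $f(6,\epsilon)\ge 1/(8\epsilon)$.

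## 1 Introduction

Vertex sparsification asks how far a network can be compressed when only its behavior at a few vertices matters. We study the version introduced by Leighton and Moitra [LM10], in which that behavior is the ability to route multicommodity flow.

A *network* $G$ is an undirected graph with nonnegative edge capacities $\operatorname{cap}(e)$ and a set $T$ of $k$ *terminals*. Each pair of terminals is a *commodity*. A demand vector $\mathbf d\in\mathbb R_{\ge0}^{\binom T2}$ is *feasible* if all its demands can be routed simultaneously within the capacities. The feasible vectors form the *demand polytope* $\mathcal D(G)$.

**Definition 1.1 (Flow Sparsifier).** A network $H$ with the same terminals as $G$ is a *flow sparsifier of quality $1+\epsilon$* if
$$\mathcal D(G)\subseteq\mathcal D(H)\subseteq(1+\epsilon)\mathcal D(G).$$
Let $f(k,\epsilon)$ be the least $n$ such that every $k$-terminal network has such a sparsifier with at most $n$ vertices.

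### 1.1 Results

The main theorem of Krauthgamer and Mosenzon [KM23] is that $f(k,0)=\infty$ for all $k\ge6$. Their proof gives $f(6,\epsilon)\ge(\log(1/\epsilon))^{1/4-o(1)}$. For $k\ge 10$ they also announce the lower bounds $\tilde\Omega(k/\epsilon^{1/6})$ and $\tilde\Omega(\min\{2^{k/8},k/\epsilon^{1/2}\})$. They leave the growth of $f$ open. We determine it, up to the constant in the top exponent.

**Theorem 1.2.** There are absolute constants $k_0,c_0,C_0>0$ such that for all $k\ge k_0$ and $0<\epsilon\le k^{-C_0}$,
$$2^{(1/\epsilon)^{c_0k^2}}\le f(k,\epsilon)\le 2^{(1/\epsilon)^{C_0k^2}}.$$

The lower bound cannot be obtained from cuts, because all terminal cuts can be preserved exactly with $2^{2^k}$ vertices [HKNR98]. In contrast, the theorem gives size $2^{2^{\Theta(k^2\log k)}}$ already at $\epsilon=k^{-C_0}$. It cannot be obtained by counting information either, because $(k/\epsilon)^{O(k^2)}$ numbers describe $\mathcal D(G)$ to within a factor $1+\epsilon$ [AGK14]. Thus a network can be exponentially less succinct than a data structure.

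The constant $k_0$ is large and we have not optimized it. For $6\le k<k_0$ we prove only the polynomial lower bound of Section 1.3.

### 1.2 Techniques and Proof Outline

A sparsifier need not resemble the input network, so we need some structure that it cannot avoid having. If two flows both saturate a network along shortest paths, they must nearly do so in every sparsifier. They therefore use nearly the same edges there, and their paths can be spliced. Repeated splicing produces Markov chains on the vertices of the sparsifier. We design the input so that these chains must carry out a computation.

Throughout, $\Sigma=\mathbb F_2^{16}$ is a fixed set of labels.

**Definition 1.3 (Program).** For $m\ge2$, an *$(m,r)$-program* consists of a finite set $\Omega$, a labeling $\Omega\to\Sigma$, and permutations $g_{i,\beta}$ of $\Omega$ for $i\in[r]$ and $\beta\in[m]$. A pair of labels is *legal* for a word $(\beta_1,\dots,\beta_r)$ if it is the pair of labels of $\omega$ and $g_{r,\beta_r}\cdots g_{1,\beta_1}(\omega)$ for some $\omega\in\Omega$.

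**Definition 1.4 (Simulation).** A *simulation* of such a program consists of finite probability spaces $(S_0,p_0),\dots,(S_r,p_r)$, labelings of $S_0$ and $S_r$ by $\Sigma$, and a coupling $K_{i,\beta}$ of $p_{i-1}$ and $p_i$ for all $i$ and $\beta$. Every word defines a Markov chain $s_0,\dots,s_r$ with $(s_{i-1},s_i)\sim K_{i,\beta_i}$. The *error* is the maximum, over all words, of the probability that the labels of $(s_0,s_r)$ are illegal. The *width* is $\max_i|S_i|$.

A simulation cannot simply remember its input, since the law of $s_i$ does not depend on the word. Sections 2, 3 and 4 prove the following three propositions.

**Proposition 1.5 (Sparsifiers Simulate Programs).** For every $(m,r)$-program there is a network with $O(\sqrt r)$ terminals, such that for $\epsilon>0$ every $n$-vertex sparsifier of quality $1+\epsilon$ yields a simulation of width $O(n)$ and error at most $(mr)^{O(1)}\sqrt\epsilon$. The constants do not depend on the program.

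**Proposition 1.6 (A Program with No Narrow Simulation).** There is a constant $\eta_0>0$ such that whenever $m^q\ge300$, some $(m,12q)$-program has the following property. Every simulation with error at most $\eta_0$ has width at least $2^{m^q/18-2}$.

**Proposition 1.7 (Upper Bound).** For all $k\ge2$ and $0<\epsilon<1$, we have $f(k,\epsilon)\le2^{(k/\epsilon)^{O(k^2)}}$.

*Proof of Theorem 1.2.* The upper bound follows from Proposition 1.7. For the lower bound, note that adding isolated terminals shows that $f$ is nondecreasing in $k$. Take $q=\lfloor c_1k^2\rfloor$ and $m=\lfloor\epsilon^{-c_2}\rfloor$, and apply Proposition 1.5 to the program of Proposition 1.6.

If $c_1$ is small and $k_0$ is large, then $q\ge1$ and the network has at most $k$ terminals. If $c_2$ is small and $C_0$ is large, then $m\ge300$ and the error is at most $\epsilon^{1/4}\le\eta_0$. Hence every sparsifier has $\Omega(2^{m^q/18})$ vertices, and $m^q=(1/\epsilon)^{\Omega(k^2)}$. ∎

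### 1.3 Six Terminals

Comparing two saturating flows also sharpens the analysis of the original example of [KM23].

**Theorem 1.8.** For every integer $M\ge1$ there is a $6$-terminal network on $M+5$ vertices, all of whose sparsifiers of quality $1+\epsilon$ have at least $(M+1)(1-2M\epsilon)$ vertices. Consequently, $f(k,\epsilon)\ge1/(8\epsilon)$ for all $k\ge6$ and $\epsilon>0$.

In particular, an exact sparsifier of this network saves at most four vertices. The proof is in Section 5.

### 1.4 Related Work

Andoni, Gupta and Krauthgamer [AGK14] raised the question of $(1+\epsilon)$-sparsifiers whose size depends only on $k$ and $\epsilon$. Chen and Tan [CT24] showed that contracting vertex sets achieves this for five terminals but not for six. Chen, Tan and Yang [CTY26] proved further lower bounds for contractions and their convex combinations. These lower bounds do not apply to general sparsifiers, and the construction in Proposition 1.7 is not a contraction.

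Our proofs use several existing ideas.

- Confining a flow by saturating edges that lead to terminals comes from [KM23]. Hard networks built from shortest terminal paths appear in [CT24].
- The table trick in Lemma 3.1 adapts Potechin's amortized branching programs [Pot17].
- Section 3 uses expander codes [SS96] and small-bias sets [NN93]. Forcing a large state space by local tests and a spectral gap is an idea familiar from quantum self-testing [dlS22].
- The upper bound combines a discretization of the demand polytope as in [AGK14], the connection to Lipschitz extension [MM16], and the smoothing method of Bourgain and Begun [Beg99].

### 1.5 Preliminaries

Metrics may vanish on distinct points. The *volume* of a metric $\rho$ on $V(G)$ is $\sum_e\operatorname{cap}(e)\rho(e)$. For $\mu\in\mathbb R_{\ge0}^{\binom T2}$, linear programming duality gives
$$\phi_G(\mu):=\max_{\mathbf d\in\mathcal D(G)}\langle\mu,\mathbf d\rangle=\min\{\text{volume of }\rho:\ \rho\ge\mu\text{ on }T\}.$$
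If $\mu$ is a metric, some minimizer equals $\mu$ on $T$, and we call it an *optimal extension*. Demand polytopes are down-closed, so $H$ has quality $1+\epsilon$ if and only if $\phi_G\le\phi_H\le(1+\epsilon)\phi_G$.

Flows are weighted collections of simple paths. Call $\mathbf d\in\mathcal D(G)$ *tight* for a metric $\mu$ if $\langle\mu,\mathbf d\rangle=\phi_G(\mu)$. In that case, route $\mathbf d$ by a flow $F$ in a sparsifier $H$ of quality $1+\epsilon$, and let $\rho$ be an optimal extension of $\mu$ in $H$. The *excess* $\operatorname{ex}(P)$ of a path is its $\rho$-length minus the $\mu$-distance between its ends. Subtracting $\langle\mu,\mathbf d\rangle$ from the volume of $\rho$ gives
$$\sum_e\big(\operatorname{cap}(e)-\operatorname{load}_F(e)\big)\rho(e)+\sum_PF(P)\operatorname{ex}(P)\le\epsilon\,\phi_G(\mu).\tag{1}$$

We also use a standard *repair* of couplings. Suppose the marginals of a measure on pairs are within $\ell_1$-distance $\Delta$ of two given measures of the same total mass. Then changing $O(\Delta)$ of its mass makes the marginals exact.

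## 2 Sparsifiers Simulate Programs (Proof of Proposition 1.5)

We first show that sparsifiers retain a measure-theoretic copy of a colored layered graph. We then encode the program as such a graph.

### 2.1 Colored Layered Graphs

Let $\Gamma$ be a directed graph with levels $0,\dots,L$, where $L\ge2$ and every arc goes up one level. A *full path* is a directed path from level $0$ to level $L$, and we assume that one exists. Arcs have colors in $[C]$, and all arcs have the same positive weight. Let $w_c$ be the total weight of color $c$, and assume $W=\sum_cw_c\ge1$.

Colors in the first layer of arcs are *initial*, and colors in the last layer are *final*. We assume that they occur in no other layer. We also assume, for a constant $D$, that there are at most $D$ colors of each of these two kinds, and that the colors of consecutive arcs differ by at most $D$.

A *junction* is a pair $J=(I,O)$ of color sets such that every vertex has as many incoming arcs colored in $I$ as outgoing arcs colored in $O$. A *cost function* is a map $\xi:[C]\to\{-B,\dots,B\}$, where $B\ge1$ is an integer. Costs add along paths and sequences. In a set of colored points, a *route* is a sequence that starts with an initial color and ends with a final color.

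**Lemma 2.1.** There is a network $G$ with $O(\sqrt C)$ terminals, such that every $n$-vertex sparsifier $H$ of quality $1+\epsilon$ yields:

- a finite measure space $(X,\pi)$, partitioned into color classes with $|X_c|\le4n$ and $\pi(X_c)=w_c$;
- for each junction $J=(I,O)$, a coupling $\gamma_J$ of $\pi_I$ and $\pi_O$, the restrictions of $\pi$ to these colors.

Moreover, each cost function has a set of *bad* pairs in $X\times X$ with the following properties.

(a) For every junction $J$, the bad pairs have $\gamma_J$-measure at most $(BCLW)^{O(1)}\sqrt\epsilon$.

(b) A pair that is not bad has the colors of two consecutive arcs of $\Gamma$.

(c) A route with no bad consecutive pair has at least $L$ points. If it has exactly $L$ points, its cost is at least the minimum cost of a full path.

*Proof.* **The network.** Let $D'=2D+1$, and let $\kappa$ be the least positive integer with $D'\kappa(\kappa+1)\ge C$. The *row* of a color is its residue modulo $D'\kappa$, and its *column* is its residue modulo $D'(\kappa+1)$. As an exception, each initial color gets a private row and each final color gets a private column. The two residues determine the color.

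Suppose $(c_1,c_2)$ and $(c_1',c_2')$ are color pairs of consecutive arcs. Then
$$c_1'\equiv c_1\ \text{ and }\ c_2'\equiv c_2\pmod{D'}\quad\Longrightarrow\quad c_1'-c_1=c_2'-c_2,\tag{2}$$
because the two differences are multiples of $D'$ that differ by at most $2D$. In particular, such a pair is determined by the row of $c_1$ and the column of $c_2$.

Subdivide every arc into three edges of its color. This gives a graph $\Gamma'$ with levels $0,\dots,3L$. The *phase* of a vertex is its level in $\Gamma'$ modulo $12$. Create an $a$-terminal for each phase and row, and a $b$-terminal for each phase and column. There are $O(\sqrt C)$ terminals.

For every edge $e=uv$ of $\Gamma'$, directed from $u$ to $v$, add two *legs*. One joins $u$ to the $a$-terminal $a_e$ with the phase of $u$ and the row of $e$. The other joins $v$ to the $b$-terminal $b_e$ with the phase of $v$ and the column of $e$. Give all edges and legs capacity equal to the arc weight, and forget directions. This is $G$.

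The *type* $\tau$ of $e$ consists of its color and the phase of $u$. The type and the pair $(a_e,b_e)$ determine each other, so we also write $a_\tau,b_\tau$. A *middle type* is the type of the middle edge of an arc.

**Tight demands.** For $\lambda\in[1,2]^C$, give legs length $A=2L$, middle edges of color $c$ length $\lambda_c$, and all other edges length $1$. Let $\mu_\lambda$ be the resulting terminal metric, truncated at $4A$. On distinct terminals, $\mu_\lambda=2A+\delta_\lambda$, where $\delta_\lambda$ is the undirected distance in $\Gamma'$ between their neighborhoods, truncated at $2A$.

The *basic flow* saturates the path $a_e,e,b_e$ for every edge $e$ of $\Gamma'$. For each junction $(I,O)$ and each $h\in\{0,3,6,9\}$, we also define a *switched flow*. At every vertex of phase $h$, match the incoming $I$-arcs with the outgoing $O$-arcs. For a matched pair, let $e_1,\dots,e_4$ be the path that begins with the first middle edge and ends with the second. Replace the four basic paths of these edges by the *long path*
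$$a_{e_1},\ e_1,e_2,e_3,e_4,\ b_{e_4}$$
and the three two-leg paths from $b_{e_i}$ to $a_{e_{i+1}}$. Phases distinguish the three kinds of commodities. By (2), the commodity of a long path determines both of its middle types.

All these paths are shortest, for every $\lambda$:

- Two-leg paths have the least possible length $2A$.
- A walk in $\Gamma'$ between neighbors of $a_e$ and $b_e$ has one edge or at least three. A single edge has the same length as $e$, since in the middle case its row and column are those of $e$.
- A walk between neighbors of $a_{e_1}$ and $b_{e_4}$ has four edges or at least six. With four edges it has the same two colors as the long path, by (2). Otherwise it has length at least $6$, which is at least that of $e_1,\dots,e_4$.

Each flow saturates $G$ along shortest paths, so its demand is tight for every $\mu_\lambda$. Fix a routing of each of these demands in $H$. We keep the names basic, switched and long for these routings and their paths.

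Put $\zeta=\sqrt{3W(2A+2)\epsilon}$. The right side of (1) is at most $\zeta^2$. Hence, for each $\lambda$ and each routing, the paths of excess more than $\zeta$ carry at most $\zeta$ flow. We may assume $\zeta<1/10$, since otherwise the lemma holds trivially with all pairs declared bad.

**Windows.** Take $\lambda\equiv1$, write $\delta=\delta_\lambda$, and fix an optimal extension in $H$. View every edge of $H$ as a segment of that length.

A path of the basic routing with middle type $\tau$ has a *$\tau$-window*. This is its portion at distance between $A+\frac14$ and $A+\frac34$ from its $a$-end, measured along the path. A long path with types $(\tau,\tau')$ has a $\tau$-window defined in the same way, and a $\tau'$-window measured from its $b$-end. Call a path *efficient* if its excess is at most $\zeta$.

**Claim 2.2.** Suppose a point $u$ in a $\tau$-window of an efficient path $P$ lies on an efficient path $P'$ of the basic routing. Then $P'$ has type $\tau$, and $u$ is at distance at least $A+\frac14-\zeta$ from both ends of $P'$.

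*Proof.* Let $a,b$ be the ends of $P$, and let $a',b'$ be those of $P'$. By the symmetry that reverses arcs and exchanges rows with columns, assume the window is measured from $a$. Thus $u$ is at position $A+\theta$ on $P$, with $\theta\in[\frac14,\frac34]$. Shift phases so that $a$ has phase $0$ and $b$ has phase $l\in\{1,4\}$.

Let $A+\psi(t)$ be the distance in $H$ from $u$ to a terminal $t$. The triangle inequality gives
$$\psi(t)\ge\delta(t,a)-\theta\quad(t\ne a),\qquad\psi(t)\ge\delta(t,b)-l+\theta-\zeta\quad(t\ne b).$$
Since $\delta$ is at least the cyclic distance between phases, $\psi(t)\ge\frac14-\zeta$ for all $t$. Here we use the second inequality for phase $0$ and the first for the other phases. This proves the assertion about distances.

Also $\psi(a')+\psi(b')\le1+\zeta$, so both terms are less than $1$. As $\delta$ is integral, each $t\in\{a',b'\}$ satisfies
$$\big(t=a\ \text{ or }\ \delta(t,a)\le1\big)\quad\text{and}\quad\big(t=b\ \text{ or }\ \delta(t,b)\le l\big).$$
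So $t$ has phase $0$ or $1$, which means that $a'$ has phase $0$ and $b'$ has phase $1$. By parity, $a$ and $a'$ have a common neighbor. That neighbor is interior to an arc and has only one $a$-leg, so $a'=a$. If $l=1$, the same argument gives $b'=b$, and we are done.

If $l=4$, parity gives $\delta(b',b)=3$. Let $(c_1,c_2)$ be the colors of $P$, and let $c'$ be the color of $P'$. Then there are consecutive arcs whose colors $c_1',c_2'$ lie in the columns of $c'$ and $c_2$, respectively. Since $c'$ and $c_1$ share a row, (2) applies and gives
$$c_1'-c_1=c_2'-c_2\equiv0\pmod{D'(\kappa+1)}.$$
Thus $c'$ and $c_1$ agree in both residues, and $c'=c_1$. ∎

**The measures.** Let $U_\tau$ be the union of the $\tau$-windows of all efficient paths in all our routings. Let $\operatorname{vol}$ denote length weighted by capacity, and let $w_\tau$ be the total capacity of type $\tau$ in $G$.

We bound $\operatorname{vol}(U_\tau)$ using the basic routing. By Claim 2.2, an efficient path meets $U_\tau$ only if it has type $\tau$, and then in length at most $\frac12+3\zeta$. Inequality (1) controls the other paths and the unused capacity. Therefore
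$$\operatorname{vol}(U_\tau)\le w_\tau\left(\tfrac12+3\zeta\right)+(2A+1)\zeta+\zeta^2.$$

In any routing that has $\tau$-windows, the paths containing them carry total flow $w_\tau$. Choosing a uniform point in each such window gives a measure of mass $w_\tau$. Apart from mass at most $\zeta$, this measure is dominated by $2\operatorname{vol}$ restricted to $U_\tau$. Hence the measures arising from any two routings are within $\ell_1$-distance $O((w_\tau+A)\zeta)$.

Fix one endpoint of each edge of $H$, and round every sampled point to the fixed endpoint of its edge. Rounding weakly preserves the order of points along a path. Let $X$ consist of the pairs $(\tau,u)$, where $\tau$ is a middle type and $u\in V(H)$. Each color has at most four middle types, so $|X_c|\le4n$.

The basic routing defines $\pi$. The long paths of the four switched routings of $J$ define a measure on $X\times X$, whose marginals are within $\Delta=O((W+CA)\zeta)$ of $\pi_I$ and $\pi_O$. Repair it to obtain $\gamma_J$.

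**Bad pairs.** Fix $\xi$. If $\zeta\ge1/(2BL^2)$, declare all pairs bad. Otherwise put
$$\lambda_c=1+\frac{\xi(c)+B}{2BL},$$
and let $\rho$ be an optimal extension of $\mu_\lambda$ in $H$. A pair $((\tau,u),(\tau',u'))$ is bad unless $\tau,\tau'$ are the middle types of consecutive arcs and
$$\rho(a_\tau,u)+\rho(u,u')+\rho(u',b_{\tau'})\le2A+\lambda_\tau+\lambda_{\tau'}+2+\zeta.\tag{3}$$
Property (b) holds by definition. A long path that produces a bad pair has $\rho$-excess more than $\zeta$. So the bad pairs have $\gamma_J$-measure at most $4\zeta+O(\Delta)$, which proves (a).

For (c), consider a route $(\tau_i,u_i)_{i=1}^\ell$ with $\ell\le L$, cost $z$, and no bad pair. Sum (3) over its consecutive pairs. For each interior point, subtract the inequality $\rho(a_{\tau_i},u_i)+\rho(u_i,b_{\tau_i})\ge2A+\lambda_{\tau_i}$. The triangle inequality then gives
$$\delta_\lambda(a_{\tau_1},b_{\tau_\ell})\le3\ell-2+\frac{z+B\ell}{2BL}+L\zeta.$$

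Because of the private rows and columns, these two terminals have neighbors only at levels $1$ and $3L-1$, respectively. A walk between those levels either follows a full path or has at least $3L$ edges. So if $z^*$ is the minimum cost of a full path, then
$$\delta_\lambda(a_{\tau_1},b_{\tau_\ell})\ge3L-2+\frac{z^*+BL}{2BL}.$$
Since $L\zeta<1/(2BL)$, it follows that $\ell=L$ and $z>z^*-1$. Costs are integers, so this proves (c) and Lemma 2.1. ∎

### 2.2 Rails and Chords

Fix an $(m,r)$-program and put $R=m^2$. For each $\omega\in\Omega$, the graph $\Gamma$ has a directed path called the *rail* of $\omega$. It consists of one initial arc followed by $r$ blocks. Each block has, in this order,

- $m$ *departure* arcs,
- $R-m+1$ *idle* arcs,
- $m$ *arrival* arcs, and
- one *separator* arc.

Thus $L=1+r(R+m+2)$.

For all $i,\beta,\omega$, add a *chord* in block $i$. It is a new directed path of $R$ arcs, from the head of the $\beta$th departure arc of rail $\omega$ to the tail of the $\beta$th arrival arc of rail $g_{i,\beta}(\omega)$. This respects the levels. The first $\beta^2$ arcs of the chord are *marked*, and the rest are *plain*.

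Each block has its own six colors, one for each kind of arc. As an exception, the first and last arcs of rail $\omega$ receive an initial and a final color that record the label of $\omega$. Number the colors in block order, and give all arcs weight $1/|\Omega|$. Then $C=O(r)$, $D=O(1)$ and $W=O(rm^3)$.

Apply Lemma 2.1 with $B=4m^2$. Call a quantity *negligible* if it is at most $(mr)^{O(1)}\sqrt\epsilon$, and an event *likely* if it fails with negligible probability. Let $S_0$ be the set of points of $X$ with initial colors. Let $S_i$ be the set of separator points of block $i$, so that $S_r$ has the final colors. Let $p_i$ be the restriction of $\pi$ to $S_i$. These are probability spaces of size $O(n)$.

Define a cost function $\xi_{i,\beta}$ supported on block $i$. It charges $1$ for a marked arc, $-2\beta$ for a departure arc, and $2m^2$ for an idle arc. A full path that uses a chord of index $j$ in block $i$ pays $(j-\beta)^2-\beta^2$. A path that stays on its rail there pays at least $0$. Hence
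$$\text{a full path pays }-\beta^2\text{ if it uses a chord of index }\beta\text{ in block }i,\text{ and at least }1-\beta^2\text{ otherwise.}\tag{4}$$

We need two elementary facts.

*Junction walks.* For a junction $J=(I,O)$, start with mass $\pi_{I\setminus O}$, and move it by the Markov kernel of $\gamma_J$ for as long as its color is in $I$. The kernel sends $\pi_I$ to $\pi_O$. By induction on the number of steps, the total measure of visits is at most $\pi_{I\setminus O}+\pi_O=\pi_{I\cup O}$. Hence the total measure of steps is at most $\gamma_J$, all mass eventually stops, and the stopped mass is exactly $\pi_{O\setminus I}$. Normalizing the starting mass gives a random walk. By (a), for each fixed cost function this walk likely has no bad pair.

*Averaging.* Let $Z,Z'$ be nonnegative integer random variables with $Z'\le(mr)^{O(1)}$. If $\mathbb EZ\le\mathbb EZ'$ and $Z\ge Z'$ is likely, then $Z=Z'$ is likely. Indeed, $\mathbb E(Z-Z')^+\le\mathbb E(Z'-Z)^+$, which is negligible.

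The *rail walk* is the walk of the junction in which $I$ is the set of non-final rail colors and $O$ is the set of non-initial rail colors. Its starting mass is $1$. Call it *regular* if it has $L$ points and its interior has the color sequence of a rail.

**Claim 2.3.** The rail walk is likely regular. The measure of visits by regular walks is negligibly close to $\pi$ on the rail colors.

*Proof.* The expected number of points is at most $L$. By (c) and averaging, it is likely exactly $L$. For each interior rail color $c$, apply (c) with cost $-1$ on $c$ and $0$ elsewhere. This shows that the walk likely has at most $w_c$ points of color $c$. These numbers $w_c$ sum to $L-2$, so all the bounds are equalities. Property (b) then forces the order of the colors.

The visits of regular walks are dominated by $\pi$. Their mass is negligibly less than $L$, which is the total mass of the rail colors. ∎

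**Claim 2.4.** For all $i$ and $\beta$ there is a random sequence in $X$, called a *segment*, whose first and last points have laws $p_{i-1}$ and $p_i$. Likely, its interior consists of $R+m+1$ non-separator points of block $i$ and has $\xi_{i,\beta}$-cost $-\beta^2$. For each fixed cost function, the segment likely has no bad pair.

*Proof.* In block $i$, the sets
$$I=\{\text{departure, marked, plain}\},\qquad O=\{\text{marked, plain, arrival}\}$$
form a junction with starting mass $m$. Let $Q$ be its walk. Its ends have laws $\pi_{\rm departure}/m$ and $\pi_{\rm arrival}/m$. If it has $R'$ interior points, of which $M'$ are marked, then
$$\mathbb ER'\le R,\qquad\mathbb EM'\le\frac1m\sum_{j=1}^mj^2.$$

Take a rail walk $Y$ and an independent uniform $j\in[m]$. By Claim 2.3, the $j$th departure point of $Y$ in block $i$ has a law negligibly close to that of the start of $Q$. Similarly, for another such pair $(Y',j')$, the $j'$th arrival point of $Y'$ has nearly the law of the end of $Q$. Couple $(Y,j)$, $Q$ and $(Y',j')$ so that both pairs of points likely coincide.

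Splice the prefix of $Y$, the walk $Q$, and the suffix of $Y'$. This likely gives a route with $L+(j+R')-(j'+R)$ points. For each fixed cost function, the route likely has no bad pair. The following conclusions are therefore likely.

1. By (c), $j+R'\ge j'+R$. Averaging gives equality, so the route has $L$ points.
2. Apply (c) with cost $-1$ on the two chord colors of block $i$. This gives $R'\le R$, and hence $j\ge j'$. Averaging gives $j=j'$ and $R'=R$.
3. Apply (c) to all $m$ functions $\xi_{i,1},\dots,\xi_{i,m}$. By (4), the $j$th gives $M'-2j^2\ge-j^2$. Averaging gives $M'=j^2$.

Now condition on $j=\beta$, which multiplies failure probabilities by at most $m$. Keep the part of the route from $S_{i-1}$ to $S_i$. Since $Y$ is independent of $j$, the law of the first point is negligibly close to $p_{i-1}$. The events $j=\beta$ and $j'=\beta$ differ negligibly, and $Y'$ is independent of $j'$, so the law of the last point is negligibly close to $p_i$. Repair the two marginals on a negligible event. ∎

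*Proof of Proposition 1.5.* Let $K_{i,\beta}$ be the joint law of the ends of the segment, and label $S_0$ and $S_r$ according to their colors. Fix a word $(\beta_1,\dots,\beta_r)$. Fill in each step of its Markov chain with a segment conditioned on its ends. The result is likely a route with $L$ points.

For an illegal pair $(\sigma,\sigma')$, consider the cost function
$$\xi=2\sum_i\xi_{i,\beta_i}-\mathbf 1_{\text{initial color }\sigma}-\mathbf 1_{\text{final color }\sigma'}.$$
Every full path costs at least $-2\sum_i\beta_i^2-1$. Indeed, a path that follows the word cannot collect both discounts, and by (4) any other path pays at least $2$ more before discounts.

On the other hand, outside a negligible event, if our route has labels $(\sigma,\sigma')$ then it costs $-2\sum_i\beta_i^2-2$. By (c) it then contains a bad pair, which has negligible probability. A union bound over the constantly many label pairs completes the proof. ∎

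## 3 A Program with No Narrow Simulation (Proof of Proposition 1.6)

We first show that a short program can apply an arbitrary family of permutations. Identify $[m]^q$ with the group $\mathbb Z_m^q$ of *addresses*.

**Lemma 3.1.** Let $\mathcal C$ be a finite set. Let $\Omega$ consist of the pairs $(x,\Theta)$, where $x\in\mathcal C$ and $\Theta:\mathbb Z_m^q\to\operatorname{Sym}(\mathcal C)$. For every family $(g_a)_{a\in\mathbb Z_m^q}$ of permutations of $\mathcal C$, there are $4q$ program steps that, on reading the address $a$ four times, send $(x,\Theta)$ to $(g_a(x),\Theta)$.

*Proof.* The shift $\Theta\mapsto\Theta(\cdot+a)$ takes $q$ steps, one for each digit, and so does its inverse. Perform the following operations.

1. Shift by $a$, then replace $x$ by $\Theta(0)^{-1}(x)$.
2. Shift back, then replace every entry $\Theta(a')$ by $g_{a'}\Theta(a')$.
3. Shift by $a$, then replace $x$ by $\Theta(0)(x)$.
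4. Shift back, then replace every entry $\Theta(a')$ by $g_{a'}^{-1}\Theta(a')$.

Each replacement is a permutation of $\Omega$ that does not depend on $a$, so it can be absorbed into the preceding step. The table is restored, and $x$ is acted on by $g_a\Theta(a)\Theta(a)^{-1}=g_a$. ∎

The next lemma is standard, and is proved in Appendix A. Write $|x|$ for Hamming weight, and let $\alpha=2^{-22}$.

**Lemma 3.2.** For every even $N$ there is an $(N/2)\times N$ matrix $M$ over $\mathbb F_2$, with at most $16$ ones per row and $8$ per column, such that $|Mx|\ge|x|$ whenever $|x|\le\alpha N$. Moreover, there are $z_1,\dots,z_{8N}\in\ker M$ such that every nonzero linear functional on $\ker M$ equals $1$ on at least a quarter of them.

**The program.** Take $N=2\lfloor m^q/18\rfloor\ge32$, $\mathcal C=\ker M$ and $z_0=0$. Then $\dim\mathcal C\ge N/2\ge16$.

A *view* is a singleton in $[N]$ or the support of a row of $M$. For each view $U$, choose a surjective linear map $\Lambda_U:\mathcal C\to\Sigma$ from which the restriction $x|_U$ can be decoded. Fix any surjective linear $\Lambda:\mathcal C\to\Sigma$. All these maps have fibers of equal size, so there are permutations $g_U$ of $\mathcal C$ with $\Lambda\circ g_U=\Lambda_U$.

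There are enough addresses to name all the views, and also enough to name the indices $0,\dots,8N$. Use Lemma 3.1 three times, to apply $g_U^{-1}$, then translation by $z_i$, then $g_{U'}$. Label $(x,\Theta)$ by $\Lambda(x)$. This is an $(m,12q)$-program. The legal pairs for the word $(U,i,U')$ are exactly
$$\big(\Lambda_U(y),\ \Lambda_{U'}(y+z_i)\big),\qquad y\in\mathcal C.$$

**States give approximate codewords.** Consider a simulation with error $\eta$, and let $u=s_{4q}$ and $v=s_{8q}$. Since $u$ always has law $p_{4q}$, the law $K_i$ of $(u,v)$ depends only on $i$. Given $(u,v)$, the first and last labels are independent. The law of the first depends only on $(u,U)$, and the law of the last depends only on $(v,U')$.

Independently draw labels $\sigma_U(u)$ and $\sigma'_{U'}(v)$ from these laws, for all states and all views. Define $x(u),x'(v)\in\mathbb F_2^N$ by decoding bit $j$ from $\sigma_{\{j\}}(u)$ and $\sigma'_{\{j\}}(v)$, respectively. The words $(\{j\},i,\{j\})$ show that for every $i$,
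$$\mathbb E\,|x(u)+z_i+x'(v)|\le\eta N,\qquad (u,v)\sim K_i.\tag{5}$$

Let $U'$ be the support of a row. The pattern decoded from $\sigma'_{U'}(v)$ is the restriction of a codeword, so it has even parity. The words $(\{j\},0,U')$ show that it equals $x(u)|_{U'}$, except with probability $16\eta$. Thus
$$\mathbb E\,|Mx(u)|\le8\eta N.\tag{6}$$

Add three expectations: (6), the case $i=0$ of (5), and the average of (5) over $i\in[8N]$. Fix the draws so that this sum is at most $10\eta N$.

**Clusters.** Let $\mathcal Y=\{y\in\mathbb F_2^N:|My|\le\alpha N/4\}$. For $y,y'\in\mathcal Y$, write $y\sim y'$ if $|y+y'|\le\alpha N/2$. This relation is transitive. Indeed, if $y\sim y'\sim y''$, then $|y+y''|\le\alpha N$, so
$$|y+y''|\le|M(y+y'')|\le\alpha N/2.$$
Call its classes *clusters*. The group $\mathcal C$ acts on the clusters by translation. The action is free, because nonzero codewords have weight more than $\alpha N$.

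Let $i$ be either $0$ or uniform in $[8N]$. By Markov's inequality, with probability $1-O(\eta)$ we have
$$|Mx(u)|\le\alpha N/8\quad\text{and}\quad|x(u)+z_i+x'(v)|\le\alpha N/64.$$
In that case $x(u),x'(v)\in\mathcal Y$ and $x(u)+z_i\sim x'(v)$.

Let $p$ and $p'$ be the sub-probability laws of the clusters of $x(u)$ and $x'(v)$. They do not depend on $i$. We have shown that $\|p-p'\|_1=O(\eta)$ and $\mathbb E_i\|p(\cdot+z_i)-p'\|_1=O(\eta)$. For $h=\sqrt p$, this gives
$$\mathbb E_i\|h-h(\cdot+z_i)\|_2^2\le\mathbb E_i\|p-p(\cdot+z_i)\|_1=O(\eta).$$

Let $\bar h$ be the average of $h$ over each orbit of $\mathcal C$. By Fourier expansion on each orbit and the choice of the $z_i$, the left side is at least $\|h\|_2^2-\|\bar h\|_2^2$. The support of $h$ has at most $|S_{4q}|$ clusters, so Cauchy–Schwarz gives $\|\bar h\|_2^2\le\|h\|_2^2\,|S_{4q}|/|\mathcal C|$. Finally, $\|h\|_2^2\ge1-O(\eta)$. For a small enough constant $\eta_0$, we conclude that
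$$|S_{4q}|\ge|\mathcal C|/2\ge2^{N/2-1}\ge2^{m^q/18-2}.\qquad∎$$

## 4 Upper Bound (Proof of Proposition 1.7)

We embed the network in $\mathbb R^D$ using finitely many dual solutions, and move its edges onto a grid. Rounding would distort the directions of very short edges. We therefore replace them by longer edges of smaller capacity.

Write $\|x\|$ for the maximum norm, $\|x\|_Q=\max_{j\in Q}|x_j|$ for $Q\subseteq[D]$, and $[p]$ for the point mass at $p$. A *plan* for a signed measure on a finite set $P\subset\mathbb R^D$ is an expression of it as $\sum_{p,p'\in P}a_{pp'}([p]-[p'])$ with $a_{pp'}\ge0$. Its *$Q$-cost* is $\sum a_{pp'}\|p-p'\|_Q$.

**Lemma 4.1.** Let $T\subset\mathbb R^D$ have $k\ge2$ points, and let $0<\gamma\le1/(6k)$. There is a set $P\supseteq T$ with $\log|P|\le(kD/\gamma)^{O(1)}$, and a map $\Phi$ from $\mathbb R^D$ to signed measures on $P$, such that:

- $\Phi(t)=[t]$ for all $t\in T$;
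- each difference $\Phi(x)-\Phi(y)$ has a plan whose $Q$-cost is at most $\|x-y\|_Q+3k\gamma\|x-y\|$, simultaneously for all $Q$.

*Proof.* We use induction on $k$.

**Case 1.** Some $T_1\subset T$ with $2\le|T_1|<k$ and diameter $d$ is at distance at least $e^{1/\gamma}d$ from $T\setminus T_1$.

Translate so that $0\in T_1$. Let $\chi(x)$ be $1-\gamma\ln(\|x\|/d)$ clipped to $[0,1]$, and set $\psi_1(x)=\chi(x)x$ and $\psi_2(x)=(1-\chi(x))x$. Directional derivatives satisfy $|\partial_v\chi(x)|\,\|x\|\le\gamma\|v\|$. Integrating along a segment gives
$$\|\psi_1(x)-\psi_1(y)\|_Q+\|\psi_2(x)-\psi_2(y)\|_Q\le\|x-y\|_Q+2\gamma\|x-y\|.$$
Take $\Phi_1$ for $T_1$ and $\Phi_2$ for $(T\setminus T_1)\cup\{0\}$, and put
$$\Phi=\Phi_1\circ\psi_1+\Phi_2\circ\psi_2-[0].$$
Then $\Phi(t)=[t]$ on $T$. The error coefficient is at most $2\gamma+3(k-1)\gamma(1+2\gamma)\le3k\gamma$. The recursion ends in at most $k-1$ instances of the next case, and $P$ is the union of their sets.

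**Case 2.** No such $T_1$ exists.

Start from a closest pair of $T$ and repeatedly add a nearest remaining point. This shows that the diameter of $T$ is at most $(1+e^{1/\gamma})^k$ times its minimum distance. Put $B=1/\gamma$ and $R=\lceil4D^2/\gamma^2\rceil$. Rescale so that the minimum distance is $s=kR/\gamma$.

Let $\nu_x$ be the law of $\lfloor x+Z\rfloor$, where $Z$ is uniform in $[0,R)^D$. Then $\|\nu_x-\nu_y\|_1\le2D\|x-y\|/R$. Using the same $Z$ for $x$ and $y$ gives a plan for $\nu_y-\nu_x$ with $Q$-cost at most $\|x-y\|_Q+1$. If $\|x-y\|\ge B$, the additive term is at most $\gamma\|x-y\|$.

Otherwise write $y=x+\theta v$, with $\|v\|=B$ and $0\le\theta<1$. Then
$$\nu_y-\nu_x=\theta(\nu_{x+v}-\nu_x)+\theta\int_0^1\sum_jv_j\big(\partial_j\nu_{x+u\theta v}-\partial_j\nu_{x+uv}\big)\,du.$$
The first term has a plan with $Q$-cost at most $\|x-y\|_Q+\gamma\|x-y\|$.

For the second term, direct calculation gives $\partial_j\nu_z=(E_j-\mathrm{Id})\nu_{z'}$ when $z_j\notin\mathbb Z$. Here $E_j$ is the unit shift in coordinate $j$, and $z'$ is $z$ with that coordinate rounded down. So each difference in the integrand has a plan along unit edges with cost at most $2D(B+1)/R$. The second term therefore costs at most
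$$\theta BD\cdot\frac{2D(B+1)}R\le\gamma\|x-y\|.$$

Now set
$$\Phi(x)=\nu_x+\sum_{t\in T}\big(1-\|x-t\|/s\big)^+\,\big([t]-\nu_t\big).$$
Then $\Phi(t)=[t]$. Each $[t]-\nu_t$ has a plan of cost at most $R$, so the correction adds at most $(kR/s)\|x-y\|=\gamma\|x-y\|$. The total error coefficient is at most $3\gamma$.

Finally, precompose $\Phi$ with the coordinatewise projection onto the bounding box of $T$. This increases no $Q$-distance. All measures and plans now use only $T$ and integer points within distance $B+R+2$ of the box, which gives the bound on $|P|$. ∎

*Proof of Proposition 1.7.* Treating components separately, assume that each commodity $i$ has maximum flow value $F_i>0$. Let
$$\mathcal W=\{\mu\ge0:\phi_G(\mu)\le1\},\qquad K=\binom k2,\qquad \eta=1/\lceil3K/\epsilon\rceil.$$
Let $\mathcal N$ consist of those $\mu\in\mathcal W$ for which each $\mu_i$ is a multiple of $\eta/F_i$. Since $\mu_i\le1/F_i$, we have $N:=|\mathcal N|\le(k/\epsilon)^{O(k^2)}$. The set $\mathcal N$ contains every scaled unit vector $\mathbf e_i/F_i$.

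For each $\mu\in\mathcal N$, choose a metric $\rho_\mu$ on $V(G)$ that has volume at most $1$ and dominates $\mu$ on $T$. Map each vertex to
$$x(v)=(\rho_\mu(t,v))_{\mu\in\mathcal N,\,t\in T}\in\mathbb R^{Nk}.$$
The terminals have distinct images. Let $Q_\mu$ be the block of coordinates belonging to $\mu$. The volume of $G$ is at most $1$ under $\|\cdot\|_{Q_\mu}$, and at most $N$ under $\|\cdot\|$.

Apply Lemma 4.1 to $x(T)$ with $\gamma=\epsilon/(9kN)$. The sparsifier $H$ has vertex set $P$, which has the required size. For each edge $uv$ of $G$, take the plan for $\Phi(x(u))-\Phi(x(v))$, and add capacity $\operatorname{cap}(uv)\,a_{pp'}$ to each edge $pp'$ of $H$.

For $\mu\in\mathcal N$, the metric $\|\cdot\|_{Q_\mu}$ dominates $\mu$ on $T$ and has volume at most $1+\epsilon/3$ in $H$. Every $\mu\in\mathcal W$ is at most $\mu'+\eta\sum_i\mathbf e_i/F_i$ for some $\mu'\in\mathcal N$. Hence $\phi_H(\mu)\le(1+\epsilon/3)^2\le1+\epsilon$ on $\mathcal W$. By homogeneity, $\phi_H\le(1+\epsilon)\phi_G$.

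Conversely, given a metric $\rho$ on $P$, define
$$y(v)=\sum_{p\in P}\Phi(x(v))(p)\cdot(\rho(t,p))_{t\in T}.$$
The metric $\|y(u)-y(v)\|$ agrees with $\rho$ on $T$. On each edge of $G$ it is at most $\sum a_{pp'}\rho(p,p')$, where $a$ is the plan of that edge. So its volume in $G$ is at most the volume of $\rho$ in $H$. This proves $\phi_G\le\phi_H$. ∎

## 5 Six Terminals (Proof of Theorem 1.8)

We use the network of [KM23] without its additional terminal-to-terminal edge. It has a path $s=v_0,\dots,v_M=t$ with edges of capacity $2$, and its terminals are $s,t$ and four further vertices $a,a',b,b'$. For each path edge, join its even endpoint to $a$ and $a'$, and its odd endpoint to $b$ and $b'$, by new edges of capacity $1$.

Give the path edges length $1$ and the other edges length $M/2$. Add edges $ab$ and $a'b'$ of capacity $0$ and length $1$. The resulting terminal metric $\mu$ satisfies
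$$\mu(a,b)=\mu(a',b')=1,\qquad\mu(a,a')=\mu(b,b')=\mu(s,t)=M,\qquad\mu(a,b')=\mu(a',b)=M+1.$$
The volume is $2M(M+1)$. Two demands saturate the network along shortest paths, and so are tight:

- $\mathbf d^0$ has $M$ units on each of $ab'$ and $a'b$;
- $\mathbf d^1$ has $M$ units on each of $aa'$ and $bb'$, and $2$ units on $st$.

Let $H$ be an $n$-vertex sparsifier of quality $1+\epsilon$, let $\rho$ be an optimal extension of $\mu$ in $H$, and put $\eta=2M(M+1)\epsilon$. The function $y=\frac12(\rho(a,\cdot)-\rho(a',\cdot))$ is $1$-Lipschitz. It equals $-M/2$ at $a,b$ and $M/2$ at $a',b'$. For an edge $e=uv$, put
$$y_e=|y(u)-y(v)|,\qquad z_e=(\rho(e)-y_e-1)^+.$$

Consider an $a$–$b'$ path $P$. If a step $e$ increases $\rho(a,\cdot)$ by $\rho(e)-\theta_e$, then it decreases $y$ by at most $\theta_e/2$. The numbers $\theta_e\ge0$ sum to $\operatorname{ex}(P)$, so
$$M\le\sum_{e\in P}y_e\le M+\operatorname{ex}(P).$$
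The lower bound gives $\sum_{e\in P}(\rho(e)-y_e)\le1+\operatorname{ex}(P)$, and hence $\sum_{e\in P}z_e\le\operatorname{ex}(P)$. The same bounds hold for $a'$–$b$ paths. Summing over a routing of $\mathbf d^0$ and using (1), we get
$$\sum_e\operatorname{cap}(e)\,y_e\le2M^2+\eta,\qquad\sum_e\operatorname{cap}(e)\,z_e\le\eta.$$

Now route $\mathbf d^1$, and let $F_e$ be the load of the commodity $st$ on $e$. The other two commodities use at least $2M^2$ of the first sum, so $\sum_eF_ey_e\le\eta$. Simple paths have at most $n-1$ edges, and therefore
$$2M\le\sum_eF_e\,\rho(e)\le\sum_eF_e\,(y_e+z_e+1)\le2\eta+2(n-1).$$
Thus $n\ge(M+1)(1-2M\epsilon)$. For $0<\epsilon\le1/4$, taking $M=\lfloor1/(4\epsilon)\rfloor$ gives $n\ge1/(8\epsilon)$. For larger $\epsilon$ that bound is trivial. ∎

## 6 Future Directions

Theorem 1.2 leaves two ranges of parameters open.

**Direction 1.** *Decide whether $f(6,\epsilon)$ is exponential in a power of $1/\epsilon$.*

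Our bounds are $1/(8\epsilon)\le f(6,\epsilon)\le2^{(1/\epsilon)^{O(1)}}$. Lemma 2.1 spends terminals on telling colors and phases apart, and we do not know how to do this with six.

**Direction 2.** *Determine the growth of $f(k,\epsilon)$ in $k$ for constant $\epsilon$.*

Proposition 1.7 gives a doubly exponential upper bound. In our lower bound, errors accumulate over $\Theta(k^2)$ blocks, which is why it requires $\epsilon\le k^{-C_0}$.

## A Proof of Lemma 3.2

Give each column $8$ slots and each row $16$ slots. Match the column slots to the row slots uniformly at random, and let $M$ record the number of matches modulo $2$.

Fix a set of $s$ columns, where $1\le s\le\alpha N$, and expose its $8s$ matches one at a time. Each hits a previously hit row with conditional probability at most $128s/(8N-8s)\le32s/N$. So the probability that some set of $s$ columns has at least $2s$ such collisions is at most
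$$\left(\frac{eN}s\right)^s2^{8s}\left(\frac{32s}N\right)^{2s}=\left(\frac{2^{18}es}N\right)^s\le4^{-s}.$$
These bounds sum to less than $1$, so some matching avoids all these events. With fewer than $2s$ collisions, at least $4s$ rows are hit exactly once. Hence $|Mx|\ge|x|$ whenever $|x|\le\alpha N$.

Finally, choose $z_1,\dots,z_{8N}$ independently and uniformly from $\ker M$. By Hoeffding's inequality, a fixed nonzero functional equals $1$ on fewer than a quarter of them with probability at most $e^{-N}$. There are fewer than $2^N$ such functionals, so some choice works for all of them. ∎
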